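\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\im}{{\rm i}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
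\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Reducibility of the anharmonic oscillator in any dimension\\ with time quasiperiodic unbounded perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Schr\"odinger equation on $\R^d$, $d\ge1$, with a central potential growing like $|x|^{2l}$, $l>1$, and a small time quasiperiodic perturbation. We prove reducibility, for almost every frequency in a given Diophantine class, when the perturbation is the sum of a symbol of order less than $\min\{l,2\}$ and a rotation invariant symbol of order less than $l$. An example in dimension $d\ge3$ shows that the exponent $2$ cannot be increased.
\end{abstract}

\section{Introduction}

This paper is concerned with the reducibility of the equation
\begin{equation}\label{schro}
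\im\dot\psi=(H_0+\epsilon W(\omega t))\psi ,\qquad H_0=-\Delta+V(x),\qquad x\in\R^d ,
\end{equation}
where $V\simeq|x|^{2l}$ is a central potential, $l>1$ is real and $\omega\in\R^n$. For $d=1$, Bambusi \cite{B2} proved reducibility on a set of frequencies of large measure when $W$ is a symbol of order less than $l$ (or somewhat more, if its average along the classical flow vanishes). He left open the case of higher dimension. Here we obtain reducibility for all $d$ and $n$. For example, we can treat every potential $W$ such that
\begin{equation}\label{pot}
|\partial_\phi^\alpha\partial_x^kW(x,\phi)|\le C_{\alpha,k}\langle x\rangle^{\beta-|k|},\qquad \beta<\min\{l,2\}.
\end{equation}
If $l\le2$, in particular for the quartic oscillator, this is the growth condition imposed on potentials in \cite{B2}. The exponent $2$ plays no role on the line, but it is the true threshold in higher dimension. For $d\ge3$, $n\ge2$ and integer $l\ge2$ we construct a symbol of order $\beta$ for every $\beta>2$, for which the conclusion fails for all $\epsilon\ne0$ and all Diophantine $\omega$.

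On the line, unbounded perturbations of the anharmonic oscillator were treated in \cite{BG,LY,B1,B2}. Bambusi and Montalto \cite{BM} later reached all orders below $2l-1$ for the symbols of \cite{B2}, and below $2l$ for a narrower class. In higher dimension reducibility is known, for instance, on the square torus \cite{EK} and for harmonic oscillators \cite{GP,BGMR}. There the unperturbed spectrum has an arithmetic structure which is missing here. For anharmonic oscillators the closest work is that of Bambusi and Langella \cite{BL}, who bound the Sobolev norms by $\langle t\rangle^{\varepsilon}$ for $d=2$ and integer $l$. They allow any smooth time dependence and any order below $2l$, in a class of symbols whose only potentials are polynomials. We know of no published reducibility result for \eqref{schro} with $l>1$ and $d\ge2$.

As in \cite{PT,BBM,B1,B2}, we first conjugate the system to a time independent one plus a smoothing remainder. For $d\ge2$ the resonances between $\omega$ and the classical frequencies cannot be avoided, so we keep them in the normal form. As in \cite{Bou,BL}, the normal form has finite blocks, and we show that each block is autonomous in a rotating frame. The main estimate concerns iterated commutators of observables evolved over many classical periods. It rests on a Bohr--Sommerfeld rule which is uniform in the angular momentum. We derive this rule from hypervirial relations and the Hellmann--Feynman formula, a combination used in perturbation theory since \cite{SD}.

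The remainder is removed by a KAM scheme which tolerates resonances, after Eliasson and Krikorian \cite{E,K}, followed by an exclusion of double resonances as in Anderson localization \cite{DK}. The counterexample realizes inside the oscillator the topological pump of \cite{MRH,CMC}.

\section{Statement of the main results}

We write $a\preceq b$ for $a\le Cb$, and $a\asymp b$ if $a\preceq b\preceq a$. Fix $l>1$. We assume that $V\in C^\infty(\R^d;\R)$ depends only on $r=|x|$ and that
\begin{equation}\label{V}
|\partial_x^kV|\preceq\langle x\rangle^{2l-|k|}\quad\forall k,\qquad (r^3V'(r))'\succeq r^{2l+1}\quad\text{for large }r .
\end{equation}
An example is $V=\langle x\rangle^{2l}$. Adding a constant, we take $V\ge1$. For $s\in\R$, let $\cH^s$ be the space with norm $\|\psi\|_s=\|H_0^{s/2l}\psi\|_{L^2}$.

\begin{definition}
$\cS^\beta$ is the space of the smooth functions $W(x,\xi,\phi)$ on $\R^{2d}\times\T^n$ such that, for all multi-indices,
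$$
|\partial_\phi^\alpha\partial_x^{k}\partial_\xi^{k'}W|\preceq(1+|\xi|^2+|x|^{2l})^{\frac{\beta-l|k'|}{2l}}\langle x\rangle^{-|k|}.
$$
We identify a symbol with its Weyl quantization. An operator is \emph{invariant} if it commutes with the action $\pi$ of $SO(d)$ on $L^2(\R^d)$.
\end{definition}

The class $\cS^{\beta_1,\beta_2}$ of \cite{B2} is contained in $\cS^{\beta}$ with $\beta=\beta_1+\max\{\beta_2,0\}$. For $d=1$ every operator is invariant. For $\gamma>0$ put
$$
\Omega_\gamma=\{\omega\in[1,2]^n:\ |\omega\cdot k|\ge\gamma|k|^{-n}\ \ \forall k\in\Z^n\setminus\{0\}\}.
$$
Its complement in $[1,2]^n$ has measure $O(\gamma)$.

\begin{theorem}\label{main}
Let $d,n\ge1$, assume \eqref{V}, and let $W$ be a real symbol fulfilling one of the following conditions:
\begin{itemize}
\item[\rm(A)] $W=W_1+W_2$, where $W_1\in\cS^\beta$ is invariant, $\beta<l$, and $W_2\in\cS^{\beta'}$, $\beta'<\min\{l,2\}$;
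\item[\rm(B)] $W\in\cS^\beta$ is invariant and $\beta<2l-1$.
\end{itemize}
For every $\gamma>0$ there is $\epsilon_*>0$ with the following property. For $|\epsilon|<\epsilon_*$ and almost every $\omega\in\Omega_\gamma$ there are unitary operators $U(\phi)$, $\phi\in\T^n$, with $U(0)=1$, such that $\psi=U(\omega t)\varphi$ transforms \eqref{schro} into $\im\dot\varphi=H_\infty\varphi$. Moreover:
\begin{enumerate}
\item $H_\infty$ is selfadjoint, independent of time, and $\|(1+|H_\infty|)^{s/2l}\psi\|_0\asymp\|\psi\|_s$ for all $s$. In particular its spectrum is discrete.
\item For all $s$ and $\alpha$, $\partial_\phi^\alpha U^{\pm1}$ is bounded from $\cH^{s+2l|\alpha|}$ to $\cH^s$, uniformly in $\phi$.
\item There is $b>0$ and, for every $\gamma'>0$, a closed set $\Omega(\epsilon)\subset\Omega_\gamma$ with $|\Omega_\gamma\setminus\Omega(\epsilon)|\preceq\gamma'$, on which the above constants are independent of $\epsilon,\omega$ and
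$$\|U(\phi)-1\|_{\cH^{s+1}\to\cH^s}\le C_{s,\gamma,\gamma'}|\epsilon|^b.$$
\end{enumerate}
\end{theorem}

\begin{corollary}
For these $\epsilon$ and $\omega$, the Floquet operator has pure point spectrum and the solutions of \eqref{schro} fulfill $\sup_t\|\psi(t)\|_s\le C_s\|\psi(0)\|_s$ for all $s$. This applies in particular under \eqref{pot}.
\end{corollary}

\begin{theorem}\label{sharp}
Let $d\ge3$, $n\ge2$, let $l\ge2$ be an integer and $V=1+|x|^{2l}$. There is a real $W\in\bigcap_{\beta>2}\cS^\beta$ such that, for every $\epsilon\ne0$ and every $\omega\in\bigcup_{\gamma>0}\Omega_\gamma$, equation \eqref{schro} has no reduction with properties 1 and 2. This remains true if the losses $2l|\alpha|$ in 2 are replaced by arbitrary finite ones.
\end{theorem}

\begin{remark}
For $d=1$ and $l>1$, conditions \eqref{V} and (B) cover all the equations in the main theorem of \cite{B2}. In that case the range (B) is due to \cite{BM}. What is added there is that $V$ needs no asymptotic expansion and may have several wells, that $\epsilon_*$ does not depend on $s$ and $\alpha$, and that the frequencies have full measure in $\Omega_\gamma$. We do not treat $l=1$, and we do not study the asymptotics of the eigenvalues of $H_\infty$.
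\end{remark}

\begin{remark}
We do not know what happens at the endpoint $\beta'=2$, nor whether the condition on $\beta'$ is optimal outside the cases of Theorem \ref{sharp}, for example for $d=2$ or $l<2$. The symbol in Theorem \ref{sharp} is not a potential.
\end{remark}

\section{Proof of Theorem \ref{main}}

All estimates are uniform in $|\epsilon|\le1$, $\omega\in\Omega_\gamma$ and $\phi$. A bound by $\lambda^{m+}$ means a bound by $C_\varepsilon\lambda^{m+\varepsilon}$ for every $\varepsilon>0$. In case (A) we may assume $d\ge2$, $\beta'\le\beta$ and $W_1,W_2$ real. We fix
$$
\rho=\min\{l,2\},\qquad \max\{l+1,2l-1\}<\kappa<2l,\qquad \delta=\sigma/20n,
$$
where $\sigma>0$ is small depending on $d,l,\kappa,\beta,\beta'$. The Floquet operators are $\cK_0=-\im\omega\cdot\partial_\phi+H_0$ and $\cK=\cK_0+\epsilon W$. Identities between them are meant on $C^\infty(\T^n;\bigcap_s\cH^s)$.

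\subsection{Classes of operators}

The eigenfunctions of $H_0$ are labelled by $a=(N,L)$. Here $L$ is the degree of the spherical harmonic ($L\in\{0,1\}$ if $d=1$), and $(N-L)/2$ is the number of radial nodes. Let $E_a$ be the eigenvalue, $\Pi_a$ the projector, $\lambda_a=E_a^{1/2l}$ and $\mu=L+d/2-1$. We denote by $J_p$ the components of the angular momentum, $p$ being a pair of indices. The operator $\Lambda^2=\sum_pJ_p^2+(d/2-1)^2$ equals $\mu^2$ on $\Ran\Pi_a$.

We write $P\in\cO^m$ if $P(\phi)$ has smooth matrix elements and $\partial^\alpha_\phi P$ is bounded from $\cH^{s+m+\kappa|\alpha|}$ to $\cH^s$ for all $s,\alpha$. Then $\cO^m\cO^{m'}\subset\cO^{m+m'}$. We put $\cO^{-\infty}=\bigcap_m\cO^m$, and write $P\sim\sum_jP_j$ if the order of $P-\sum_{j<J}P_j$ tends to $-\infty$.

\begin{definition}
A family of operators $P_\lambda(\phi)$, $\lambda=1,2,4,\dots$, is \emph{local} if, for some $C$,
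\begin{itemize}
\item[(i)] $\Pi_aP_\lambda\Pi_b=0$ unless $\lambda_a,\lambda_b\in[\lambda/C,C\lambda]$;
\item[(ii)] $\pi(g)P_\lambda(\phi)\pi(g)^{-1}$ is a polynomial of degree at most $C\lambda^\delta$ in the entries of $g\in SO(d)$ and in the $e^{\pm\im\phi_j}$.
\end{itemize}
It is \emph{slow} if in addition $\Pi_aP_\lambda\Pi_b=0$ for $|E_a-E_b|>C\lambda^{l-1}$.
\end{definition}

We use the same letter for a local family and for its sum $P=\sum_\lambda P_\lambda$. Commutators are again local, with $[P,P']_\lambda=\sum_{\lambda'\asymp\lambda}[P_\lambda,P'_{\lambda'}]$, and they preserve slowness. One has
\begin{equation}\label{shiftL}
\Pi_aP_\lambda\Pi_b\ne0\quad\Longrightarrow\quad|L_a-L_b|\preceq\lambda^\delta .
\end{equation}
Indeed, by (ii), $P_\lambda$ and its rotations change $J_{12}$ by at most $C\lambda^\delta$, and $\Ran\Pi_a$ is spanned by the rotations of its vectors with $J_{12}=\pm L_a$.

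\begin{definition}
Let $h_0=|\xi|^2+V$ and $\nabla=(\partial_x,\lambda^{l-1}\partial_\xi)$. A local family belongs to $\cB^m$ if, for every $M$, it coincides up to $O(\lambda^{-M})$ in the $L^2$ operator norm with the quantization of symbols $p_\lambda$, supported in $h_0\asymp\lambda^{2l}$, such that
$$
|p_\lambda|\preceq\lambda^{m+},\qquad|\nabla^kp_\lambda|\preceq\lambda^{m+}\langle x\rangle^{-1}\quad(k\ge1).
$$
It belongs to $\cA^m\subset\cB^m$ if the same holds with $\lambda^{-1}$ in place of $\langle x\rangle^{-1}$. The subscript ``inv'' denotes the families of invariant operators.
\end{definition}

\begin{lemma}\label{calc}
{\rm(a)} $[\cA^m,\cB^{m'}]\subset\cB^{m+m'-l}$ and $[\cA^m,\cA^{m'}]\subset\cA^{m+m'-l}$.

{\rm(b)} $\partial_\phi$ and $[J_p,\cdot]$ map $\cA^m$ to $\cA^{m+\delta}$.

{\rm(c)} $\cS^m\subset\cB^m+\cO^{-\infty}$, and invariant symbols belong to $\cB^m_{\rm inv}+\cO^{-\infty}$.
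\end{lemma}

\begin{proof}
We use the Weyl calculus \cite[Sect.~18.5--18.6]{H} of the metric $|dx|^2+h_0^{(1-l)/l}|d\xi|^2$. In this calculus $h_0$ is elliptic and the Sobolev spaces are the $\cH^s$. Up to an arbitrarily high power of $1/\lambda$, the symbol of a commutator is a finite sum of terms $\lambda^{(1-l)j}\nabla^jp\,\nabla^jp'$ with $j\ge1$. This gives (a).

The derivative of a trigonometric polynomial of degree $q$ is a combination of its translates with coefficients of total mass $q$. This gives (b).

For (c), split $W$ by a dyadic partition of unity in $h_0^{1/2l}$. The generators of the rotations and $\partial_\phi$ preserve $\cS^m$. Hence truncating the Fourier series on $SO(d)\times\T^n$ of the piece of index $\lambda$ at degree $\lambda^\delta$ changes it by $O(\lambda^{-\infty})$ in all seminorms. This yields (ii). Finally, multiply on both sides by the spectral projector of $H_0^{1/2l}$ on $[\lambda/C,C\lambda]$. The error is smoothing and $O(\lambda^{-\infty})$, since for the discarded energies $E$ the symbol $h_0-E$ is elliptic on the support of the piece.
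\end{proof}

\subsection{Lie transforms and normal forms}

\begin{lemma}\label{NF}
Let $\cP_0\supset\cP_1\supset\cdots$ and $\cX_0,\cX_1,\dots$ be linear spaces with
$$\cP_j,\cX_j\subset\cO^{\kappa-j\sigma},\qquad \partial_\phi\cX_j\subset\cO^\kappa,\qquad[\cX_j,\cP_i]\subset\cP_{i+j+1}.$$
Assume that to each symmetric $P\in\cP_j$ one can associate symmetric $X\in\cX_j$ and $Z\in\cP_j$ with
\begin{equation}\label{homo}
\im[\cK_0,X]-P+Z\in\cP_{j+1}.
\end{equation}
Let $P\sim\sum P_j$, with $P$ and $P_j\in\cP_j$ symmetric. Then there is a unitary $U\in\cO^0$ such that $U^*(\cK_0+\epsilon P)U=\cK_0+\epsilon P'$ and $P'\sim\sum Z_j$, where $Z_j$ is associated to an element of $\cP_j$.
\end{lemma}

\begin{proof}
By \eqref{homo}, $XH_0^{-1}$ and $[X,H_0]H_0^{-1}$ are bounded on every $\cH^s$. Hence $X$ is essentially selfadjoint and $e^{-\im\epsilon X}$ is bounded on every $\cH^s$ (see \cite{MR}). Duhamel's formula then gives $e^{-\im\epsilon X}\in\cO^0$.

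Suppose that after $j$ steps the perturbation is $\sim Z_0+\dots+Z_{j-1}+\sum_{i\ge j}P_i^{(j)}$, with $P_i^{(j)}\in\cP_i$. Let $X_j,Z_j$ be associated to $P^{(j)}_j$ and conjugate by $e^{-\im\epsilon X_j}$. The Taylor expansion in iterated commutators is asymptotic, because its remainders are integrals of conjugates of elements of $\cP_J$, with $J\to\infty$. By \eqref{homo} it replaces $P_j^{(j)}$ by $Z_j$, and all the new terms lie in $\cP_{j+1}$.

Multiplying $X_j$ on both sides by $1_{[T_j,\infty)}(H_0)$ changes it by an element of $\cO^{-\infty}$, and so affects no expansion. If $T_j$ grows fast enough, the new generators tend to zero summably in the seminorms of each $\cO^{-M}$. Then $U=\prod_je^{-\im\epsilon X_j}$ converges, and the product of the factors with $j\ge J$ lies in $1+\epsilon\cO^{\kappa-J\sigma}$. The conclusion follows.
\end{proof}

We solve \eqref{homo} by time averages, as in \cite{HW}. Fix a real even $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and write
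$$
\chi(\tau)=\int k_0(s)e^{\im s\tau}ds,\qquad\frac{1-\chi(\tau)}{\im\tau}=\int k_1(s)e^{\im s\tau}ds .
$$
The functions $k_0,k_1$ are real, bounded and rapidly decreasing. For $K=H_0$ or $K=\cK_0$, and $\Theta=\Theta(\lambda)>0$, put
\begin{equation}\label{filter}
Z_\lambda=\int k_0(s)e^{\im sK/\Theta}P_\lambda e^{-\im sK/\Theta}ds,\qquad
X_\lambda=\frac1\Theta\int k_1(s)e^{\im sK/\Theta}P_\lambda e^{-\im sK/\Theta}ds .
\end{equation}
These families are local if $P$ is, and $\im[K,X]=P-Z$. Moreover $Z_\lambda$ only connects eigenvalues of $K$ at distance less than $\Theta$.

\subsection{Main lemmas}

The next three lemmas are proved in Sect.~\ref{proofs}. The first is the Bohr--Sommerfeld rule. It is important that $F$ is smooth in $\mu^2$, and not just in $\mu$.

\begin{lemma}\label{BS}
One has $1+|a|\asymp\lambda_a^{l+1}$. Given $C_0$ and $M$, for large $\lambda$ there is a smooth function $F(E,u)$ on the rectangle $C_0^{-1}\le E/\lambda^{2l}\le C_0$, $0\le u\le C_0\lambda^{2l+2}$, such that
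$$N=F(E_a,\mu^2)+O(\lambda^{-M})$$
whenever $(E_a,\mu^2)$ lies in the rectangle. For $i\ge0$ and $j\ge1$ it fulfills
\begin{equation}\label{Fest}
\partial_EF\asymp\lambda^{1-l},\qquad|\partial_E^iF|\preceq\lambda^{l+1-2li},\qquad|\partial_E^i\partial_u^jF|\preceq\lambda^{-l-1-2li}(u+\lambda^{2l})^{1-j}.
\end{equation}
\end{lemma}

Thus distinct eigenvalues with the same $\mu^2$ are at distance $\succeq\lambda_a^{l-1}$. For $d=1$ this applies to all the eigenvalues. For $\lambda_a\asymp\lambda_b\asymp\lambda$, Taylor's formula gives
\begin{gather}
|a-b|\preceq1+\lambda^{1-l}|E_a-E_b|+|L_a-L_b|,\qquad|E_a-E_b|\preceq\lambda^{l-1}|a-b|,\label{shift}\\
E_a-E_b=\nu(b)\cdot(a-b)+O(\lambda^{-2}|a-b|^2),\qquad \nu(b)\in\R^2,\quad|\nu(b)|\asymp\lambda^{l-1}.\label{freq}
\end{gather}
From now on $P^t=e^{\im tH_0}Pe^{-\im tH_0}$.

\begin{lemma}\label{egorov}
If $P\in\cB^m$ and $k$ is bounded and rapidly decreasing, the family $\int k(s)P_\lambda^{s\lambda^{1-l}}ds$ belongs to $\cA^m$. If $P\in\cA^m$, the family $P_\lambda^{s\lambda^{1-l}}$ belongs to $\cA^m$, uniformly for bounded $s$.
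\end{lemma}

\begin{lemma}\label{comm}
Let $d\ge2$. There is $C_1=C_1(d)$ such that, with $\rho'=\rho-C_1\sigma$,
\begin{equation}\label{multi}
\big\|[P_{1,\lambda}^{t_1},[P_{2,\lambda}^{t_2},\dots,P_{k,\lambda}^{t_k}]\dots]\big\|\preceq\lambda^{-(k-1)\rho'+}
\end{equation}
for every $k\ge1$, all slow $P_1,\dots,P_k\in\cA^0$ and all $|t_i|\preceq\lambda^\sigma$. The estimate is uniform when the constants in the definitions of the $P_i$ are.
\end{lemma}

\subsection{The smoothing theorem}

\begin{theorem}\label{smoothing}
For $|\epsilon|\le1$ and $\omega\in\Omega_\gamma$ there are a unitary $U_0\in\cO^0$, an operator $R\in\cO^{-\infty}$ and an orthonormal basis $(e_j)_{j\ge1}$ of $L^2(\R^d)$ in which
\begin{equation}\label{Kprime}
\cK':=U_0^*\cK U_0=-\im\omega\cdot\partial_\phi+\diag(\cE_j)+\epsilon R(\phi).
\end{equation}
Here $j^{1/C}\preceq\cE_j\preceq j^C$ and $\|\psi\|_s^2\asymp\sum_j\cE_j^{s/l}|\langle e_j,\psi\rangle|^2$.
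\end{theorem}

\begin{proof}
In case (B), omit all the summands containing $\beta'$.

\emph{Step 1: averaging over the fast motion.} Take
$$
\cP_j=\cB_{\rm inv}^{\beta-j\sigma}+\cB^{\beta'-j\sigma},\qquad\cX_j=\cA_{\rm inv}^{\beta-l+1-j\sigma}+\cA^{\beta'-l+1-j\sigma}.
$$
Since $\beta<2l-1$, Lemma \ref{calc} gives $[\cX_j,\cP_i]\subset\cP_{i+j+1}$. Use \eqref{filter} with $K=H_0$ and $\Theta=c_0\lambda^{l-1}$, where $c_0$ is small depending on the family. By Lemma \ref{egorov}, $X\in\cX_j$. Since $l>1$, we have $\omega\cdot\partial_\phi X\in\cP_{j+1}$, so \eqref{homo} holds.

Lemma \ref{NF} gives a new perturbation $\sim\sum_j(D_j+S_j)$, where $D_j\in\cA^{\beta-j\sigma}_{\rm inv}$ and $S_j\in\cA^{\beta'-j\sigma}$ are slow. Invariant operators commute with $\Lambda^2$. By the lower bound on the gaps, each $D_{j,\lambda}$ therefore commutes with $H_0$.

\emph{Step 2: the resonant normal form.} Let $\cD^m$ consist of the families in $\cA^m_{\rm inv}$ which commute with $H_0$. These operators commute with each other. Indeed, for $d\ge2$ an eigenspace of $H_0$ contains each irreducible representation of $SO(d)$ at most once, and for $d=1$ the spectrum is simple.

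Let $\cW^m$ consist of the local families which, up to $O(\lambda^{-\infty})$, are finite sums of terms
$$\lambda^{m+(k-1)\rho'}\int[P_{1,\lambda}^{t_1},[\dots,P_{k,\lambda}^{t_k}]\dots]\,d\mathfrak m .$$
Here $\mathfrak m$ is a complex measure of bounded mass, depending on $\lambda$ and $\phi$, on a set of commutators satisfying uniformly the assumptions of Lemma \ref{comm}. By that lemma such families have norm $\preceq\lambda^{m+}$. Clearly $S_j\in\cW^{\beta'-j\sigma}$. The Jacobi identity gives
$$
[\cW^m,\cW^{m'}]\subset\cW^{m+m'-\rho'},\qquad[\cD^m,\cW^{m'}]\subset\cW^{m+m'-l}.
$$
For the second inclusion we also used $[D,P^t]=[D,P]^t$ and Lemma \ref{calc}(a). Now take
$$
\cP_j=\cD^{\beta-j\sigma}+\cW^{\beta'-j\sigma},\qquad\cX_j=\cD^{\beta+\sigma-j\sigma}+\cW^{\beta'+\sigma-j\sigma}.
$$
Then $[\cX_j,\cP_i]\subset\cP_{i+j+1}$. In case (A) this follows from $\beta+2\sigma\le l$ and $\beta'+2\sigma\le\rho'$, and in case (B) the commutators vanish.

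Use \eqref{filter} with $K=\cK_0$ and $\Theta=\lambda^{-\sigma/2}$. The integrand contains $P_\lambda(\phi+\omega t)^t$ with $t=s\lambda^{\sigma/2}$, and the times $|t|>\lambda^\sigma$ contribute $O(\lambda^{-\infty})$. Hence $X\in\cX_j$ and $Z\in\cP_j$, and Lemma \ref{NF} applies again.

Put $Z=\sum_j\sum_{\lambda\ge T_j}Z_{j,\lambda}$, with $T_0$ large and $T_j$ growing fast. We have conjugated $\cK$ to $\cK_0+\epsilon Z$ modulo $\epsilon\cO^{-\infty}$, with $Z\in\cO^\kappa$. Denote by $\hat Z(k)$ the Fourier coefficients in $\phi$. If $\Pi_a\hat Z(k)\Pi_b\ne0$, then $\lambda_b$ is as large as we wish and, by \eqref{shiftL} and \eqref{shift},
\begin{equation}\label{res}
|k|+|a-b|\le\lambda_b^{2\delta},\qquad|E_a-E_b+\omega\cdot k|\le\lambda_b^{-\sigma/3}.
\end{equation}

\emph{Step 3: elimination of time.} If $\Pi_a\hat Z(k)\Pi_b\ne0$, we join $a$ and $b$ and call $(m,k)=(a-b,k)$ a resonance at $b$. Then $-(m,k)$ is a resonance at $a$. By \eqref{freq}, with $\lambda=\lambda_b$,
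$$|\nu(b)\cdot m+\omega\cdot k|\preceq\lambda^{-\sigma/3}.$$
If $m=0$, the Diophantine condition gives $k=0$.

Any two nonzero resonances $(m,k)$, $(m',k')$ at $b$ are parallel. Indeed, if $m,m'\in\Z^2$ were independent we would get $|\nu(b)|\preceq\lambda^{4\delta}$, contradicting \eqref{freq}. So $pm=p'm'$ for some nonzero integers $p,p'$ of size at most $\lambda^{2\delta}$. Then $|\omega\cdot(pk-p'k')|\preceq\lambda^{2\delta-\sigma/3}$. Since $(4n+2)\delta<\sigma/3$, this forces $pk=p'k'$.

It follows that all the resonances of a connected component with more than one point are integer multiples of one vector $(m_0,k_0)$, with $m_0\ne0$. Let $a_0$ be a point of least energy of the component and $\lambda=\lambda_{a_0}$. The component lies on the line $a_0+\Z m_0$, which contains $O(\lambda^{l+1})$ labels with $\lambda_a\le2\lambda$. Along a simple path through such labels the energy changes by $O(\lambda^{l+1+2\delta})=o(\lambda^{2l})$, by \eqref{res}. So no path from $a_0$ leaves the region $\lambda_a\le2\lambda$.

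For $a=a_0+jm_0$ in the component put $k_a=jk_0$, and for isolated labels put $k_a=0$. Then $|k_a|\preceq\lambda_a^{l+1+2\delta}\le\lambda_a^\kappa$, and every resonance has $k=k_a-k_b$. Hence $\sum_ae^{\im k_a\cdot\phi}\Pi_a\in\cO^0$ conjugates $\cK_0+\epsilon Z$ to $-\im\omega\cdot\partial_\phi+A_0$, where
$$
A_0=H_0+\sum_a(\omega\cdot k_a)\Pi_a+\epsilon Z(0).
$$
Since $\kappa<2l$ and $T_0$ is large, $H_0/2\le A_0\le2H_0$. Moreover $A_0$ is block diagonal, and $\lambda_a$ varies at most by a factor $2$ in each block. Diagonalize the blocks and order the eigenvalues $\cE_j$ increasingly. Their polynomial bounds follow from the min-max principle.
\end{proof}

\subsection{KAM theory and end of the proof}

We have no control on the dependence of \eqref{Kprime} on $\omega$. So we work at fixed $\omega$, and impose the nonresonance conditions on the original operator. The following lemma is proved in the appendix.

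\begin{lemma}\label{KAM}
There are $\epsilon_*>0$ and $K_0>1$ such that the following holds for $|\epsilon|<\epsilon_*$ and $\omega\in\Omega_\gamma$, with $K_{p+1}=K_p^{3/2}$. For every $p$ there is a unitary $\cV_p(\phi)$ which fixes the $e_j$ with $j>K_p$, fulfills $\|\partial_\phi^\alpha\cV_p\|\le C_\alpha K_p^{|\alpha|}$, and is such that
$$
\cV_p^*\cK'\cV_p=-\im\omega\cdot\partial_\phi+\diag(\cE_j^{(p)})+R_p,\qquad \cE_j^{(p)}\in\R,\qquad\|R_p\|=O(K_p^{-\infty}).
$$
\end{lemma}

Let $\Sigma_Q$ be the spectrum of the compression of $\cK$ to the \emph{box} spanned by the spaces $e^{\im k\cdot\phi}\Ran\Pi_a$ with $|k|\le Q$ and $E_a\le Q^2$. Let $\Omega(\epsilon)$ be the set of the $\omega\in\Omega_\gamma$ such that, for all $q\in\Z^n\setminus\{0\}$ and all $a,b$,
\begin{equation}\label{NR}
\dist(\Sigma_{|q|/4},\Sigma_{|q|/4}+\omega\cdot q)\ge\frac{\gamma'}{|q|^{\tau}},\qquad|E_a-E_b+\omega\cdot q|\ge\frac{\gamma'}{(|q|+E_a+E_b)^\tau}.
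\end{equation}
The dimension of the box is polynomial in $Q$, and the ordered eigenvalues of the compression are $Q$-Lipschitz in $\omega$. So each difference in the first condition is monotone in the direction of $q$, with slope at least $|q|/2$. For $\tau$ large we get $|\Omega_\gamma\setminus\Omega(\epsilon)|\preceq\gamma'$. As $\gamma'$ is arbitrary and $\epsilon_*$ does not depend on it, it suffices to treat $\omega\in\Omega(\epsilon)$. The constants may now depend on $\gamma'$.

Fix $\theta\in(\kappa/2l,1)$, and note that $\theta>1/2$. For $X=(i,k)$ put $e_X=e^{\im k\cdot\phi}e_i$. Given also $Y=(j,k')$, put $\cE=\max\{\cE_i,\cE_j\}$ and $\varrho(X,Y)=\cE+|k-k'|$. We say that $X$ and $Y$ are \emph{far} if
$$|k-k'|\ge4\cE^\theta\qquad\text{or}\qquad\min\{\cE_i,\cE_j\}\le\cE/2.$$

\begin{lemma}\label{sep}
If $X$ and $Y$ are far, there is a Borel set $B\subset\R$ such that
$$\|1_{\R\setminus B}(\cK')e_X\|+\|1_B(\cK')e_Y\|\le C_M\,\varrho(X,Y)^{-M}\qquad\forall M.$$
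\end{lemma}

\begin{proof}
Suppose first $|k-k'|<4\cE^\theta$. Since $R$ is smoothing, $\|(\cK'-\cE_i-\omega\cdot k)^Me_X\|\le C_M$, and similarly for $Y$. The numbers $\cE_i+\omega\cdot k$ and $\cE_j+\omega\cdot k'$ differ by at least $\cE/2-C\cE^\theta$. So the claim follows from Chebyshev's inequality.

Now let $Q=|k-k'|/4\ge\cE^\theta$, which we may assume large. Multiplication by $e^{\im k\cdot\phi}$ translates spectral measures by $\omega\cdot k$. By \eqref{NR} it suffices to prove the following: if $\cE_j^\theta\le Q$, the spectral measure of $e_{(j,0)}$ has mass $O(Q^{-\infty})$ outside the $Q^{-\tau-1}$-neighborhood of $\Sigma_Q$.

Fix $c\in(0,1/4]$ so small that $\cE_i^\theta\le Q$ for $i\le Q^c$. Choose $p$ with $K_p\le Q^c<K_{p+1}$. Expanding $\cV_p^*e_j$, we see that up to $O(Q^{-\infty})$ the vector $e_{(j,0)}$ is a combination, with coefficients bounded by $1$, of the polynomially many unit vectors
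$$v=\cV_pe_{(i,k)},\qquad\cE_i^\theta\le Q,\quad|k|\le Q^{1/2}.$$
Each of them fulfills $(\cK'-\nu)v=O(Q^{-\infty})$ for some real $\nu$. Moreover
$$\|\partial_\phi^\alpha(U_0v)\|_s\preceq Q^{(s+\kappa|\alpha|)/2l\theta},\qquad s\ge0 .$$
Since $\kappa<2l\theta$ and $1/\theta<2$, the part of $U_0v$ outside the box is $O(Q^{-\infty})$ in all these seminorms. So the part inside the box is an approximate eigenvector of the compression, and $\dist(\nu,\Sigma_Q)=O(Q^{-\infty})$. This proves the assertion for each $v$, and hence for $e_{(j,0)}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Given $X$, all but finitely many $Y$ are far from it. By Lemma \ref{sep}, $\sup_t|\langle e_Y,e^{-\im t\cK'}e_X\rangle|$ is square summable in $Y$. So the orbit of $e_X$ is precompact, and $\cK'$ has pure point spectrum.

\emph{Localization of the eigenvectors.} Let $\cK'u=\nu u$ and $\|u\|=1$. By Lemma \ref{sep}, the components of $u$ fulfill
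\begin{equation}\label{min}
\min\{|u_X|,|u_Y|\}\le C_M\,\varrho(X,Y)^{-M}\qquad\text{if $X,Y$ are far}.
\end{equation}
Choose $i$ with $\sum_k|u_{(i,k)}|^2\ge1/(2i^2)$. Use \eqref{min} and the inequality $xy\le(x+y)\min\{x,y\}$ for $x,y\ge0$. For $Q\ge4\cE_i^\theta$ we get
$$
\frac1{4i^4}\le\sum_{k,k'}|u_{(i,k)}|^2|u_{(i,k')}|^2\preceq Q^n\max_k|u_{(i,k)}|^2+Q^{-1}.
$$
Hence $|u_{(i,k)}|\succeq\cE_i^{-C}$ for some $k$. After multiplying $u$ by $e^{-\im k\cdot\phi}$ this holds at $X=(i,0)$. We then call $u$ \emph{centered}, with energy $\cE_i$. For $M>C$ and large $\varrho$, the minimum in \eqref{min} cannot be $|u_X|$. Therefore
\begin{equation}\label{decay}
|u_Y|\le C'_M\,\varrho(X,Y)^{-M}\qquad\text{for all $Y$ far from $X$}.
\end{equation}
Also $|\nu-\cE_i||u_X|\le\|Re_X\|$, so that $|\nu-\cE_i|\preceq1$.

\emph{Construction of $U$.} Choose one eigenvalue in each class modulo $\omega\cdot\Z^n$ and an orthonormal basis of its eigenspace, and center each of these vectors. We obtain eigenvectors $u_m$, with eigenvalues $\nu_m$ and energies $\cE(m)$, such that the $e^{\im k\cdot\phi}u_m$ form an orthonormal basis of $L^2(\T^n\times\R^d)$. They are smooth by \eqref{decay}. Taking Fourier coefficients of $\langle u_m(\phi),u_{m'}(\phi)\rangle$ shows that the $u_m(\phi)$ are orthonormal for each $\phi$. By Parseval's identity they are complete for almost every $\phi$.

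If $\cE(m)\le E$, at least half of the mass of $u_m(0)$ lies on the $e_j$ with $\cE_j\le CE$. So the number of such $m$ is polynomial in $E$. Give $\ell^2$ the scale of norms with weights $\cE(m)^{s/2l}$, and let $\cV(\phi):\ell^2\to L^2$ be the isometry with columns $u_m(\phi)$.

By \eqref{decay}, the entries of $\cV$ far from the centers form a smoothing operator. The remaining part is therefore bounded. It only connects comparable energies, and on the energies of size $E$ it is a trigonometric polynomial of degree $O(E^\theta)$. By Bernstein's inequality, $\partial_\phi^\alpha\cV$ and $\partial^\alpha_\phi\cV^*$ lose at most $2l\theta|\alpha|$ in the index $s$. In particular $\cV\cV^*=1$ for all $\phi$, by continuity. With $\tilde U=U_0\cV$, the operators
$$
U(\phi)=\tilde U(\phi)\tilde U(0)^*,\qquad H_\infty=\tilde U(0)\diag(\nu_m)\tilde U(0)^*
$$
give the reduction and fulfill 1 and 2.

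\emph{Closeness to the identity.} Let $Q=|\epsilon|^{-c}$ with $c$ small, and consider the $m$ with $\cE(m)\le Q^{1/2}$. The vector $f_m=U_0u_m$ is $O(Q^{-\infty})$ outside $\{|k|\le Q,\ E_a\le Q\}$, and $\|(\cK_0-\nu_m)f_m\|\preceq|\epsilon|Q$. By the second condition in \eqref{NR}, in this set $|E_a+\omega\cdot k-\nu_m|\succeq Q^{-\tau}$, except for one value $k=k_m$. So $f_m$ differs from its Fourier mode $k_m$ by $O(|\epsilon|Q^{C})$, uniformly in $\phi$.

Since $\|\partial_\phi f_m\|\preceq\cE(m)^\theta$, for small $\epsilon$ we have $|k_m|\preceq\cE(m)^\theta$. Hence replacing $u_m$ by $e^{-\im k_m\cdot\phi}u_m$ preserves 1 and 2. After this replacement, summing over these $m$ and using the weight for the others, we get
$$\|U(\phi)-1\|_{\cH^1\to\cH^0}\preceq|\epsilon|Q^{C}+Q^{-1/4l}\preceq|\epsilon|^{2b}$$
for some $b>0$. Interpolation with the bound on $\cH^{2s}$ gives 3.
\end{proof}

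\section{Proof of the main lemmas}\label{proofs}

\subsection{Proof of Lemma \ref{BS}}\label{sBS}

Put $\hbar=\lambda^{-l-1}$, $z=|x|^2/\lambda^2$, $v(z)=\lambda^{-2l}V(x)$ and $m=\hbar^2\mu^2$. Put also $\tilde z=z+\lambda^{-2}$ and $\tilde m=m+\lambda^{-2}$. By \eqref{V},
$$
v\asymp\tilde z^l,\qquad|v^{(k)}|\preceq\tilde z^{l-k},\qquad(zv)''\succeq z^{l-1}\quad\text{for }z\ge C\lambda^{-2}.
$$
For $s\in[0,1]$ let $v_s=(1-s)z+sv$. Let $e(s)$ be the eigenvalue with label $a$ of $-\hbar^2\Delta+v_s$, in the variable $x/\lambda$. Denote by $\langle f\rangle$ the expectation of $f(z)$ in the corresponding state. The function $e$ is continuous and, by the Hellmann--Feynman formula,
\begin{equation}\label{HF}
e(0)=2\hbar(N+d/2),\qquad e(1)=E_a/\lambda^{2l},\qquad e'(s)=\langle v-z\rangle\quad(s>0).
\end{equation}
For $0<\varepsilon\le1$ one has $\varepsilon z-C\varepsilon^{l/(l-1)}\le v_s\le z+C\tilde z^l$. So min-max gives
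$$\sqrt\varepsilon\,e(0)-C\varepsilon^{l/(l-1)}\le e(s)\le e(0)+Ce(0)^l+o(1).$$
Thus $e(1)\asymp1$ implies $e(s)\asymp1$ for all $s$. This proves $1+|a|\asymp\lambda_a^{l+1}$. We shall show that \eqref{HF} is a closed differential equation for $e$, up to $O(\lambda^{-M})$.

Regard $e\asymp1$ and $0\le m\preceq1$ as parameters, and put
$$y(z)=z(e-v_s(z)),\qquad q=y-m .$$
There is $z_0>0$ such that $y'\ge e/2$ on $[0,z_0]$ and $-y''\succeq1$ on $[z_0/2,\infty)$. So $y$ has a unique, nondegenerate, maximum $y_*$, attained at some $z_*$. The function $w=\operatorname{sgn}(z-z_*)\sqrt{y_*-y}$ is a coordinate, and
$$q=\varsigma-w^2,\qquad\varsigma=y_*-m .$$
Fix $z_1$ such that $q\le-1$ for $z\ge z_1/2$. On $[0,z_1]$ one has $w'\asymp1$.

Let $\cC$ be the algebra of the functions of $(z,e,m)$, $z\le z_1$, which stay bounded, uniformly in $s$ and $\lambda$, under any product of the vector fields $\tilde z\partial_z$, $\partial_e$, $\tilde m\partial_m$. It contains $v,v',y,y',y'',w,w'$. For $\varsigma>0$ put
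\begin{equation}\label{I}
I(f)=\frac1\pi\int_{q>0}\frac{f\,dz}{\sqrt q}=\frac1\pi\int_0^\pi\frac f{w'}\Big|_{w=\sqrt\varsigma\cos\vartheta}d\vartheta,\qquad\text{so that}\quad I(1)\asymp1 .
\end{equation}

\emph{The hypervirial relation.} The probability density of $z$ is $\varrho=\psi^2$, where $4\hbar^2(z\partial_z)^2\psi+q\psi=0$. It is $z^\mu$ times a smooth function, and it solves
$$2\hbar^2(z(z\varrho')')'+2q\varrho'+q'\varrho=0.$$
Multiply by $p\in C_c^\infty([0,z_1))$ and integrate by parts. The boundary term near $0$ is
$$2p\,(\hbar^2(z\partial_z)^2\varrho+q\varrho)+O(z^{\mu+1})=O(z^{\mu+1}),$$
because $q(0)=-\hbar^2\mu^2$. Since $\mu>-1$, we get
\begin{equation}\label{virial}
\langle\cL p\rangle=-2\hbar^2\langle(z(zp')')'\rangle,\qquad\cL p:=2qp'+q'p .
\end{equation}
If $p\in\cC$, then $\hbar^2(z(zp')')'\in\hbar^2\lambda^2\cC=\lambda^{-2l}\cC$.

In the variable $\sqrt z$, the effective potential minus $e$ is $-(q+\hbar^2/4)/z$. So the Agmon distance of $\{q\le-\hbar^{1/4}\}$ from the allowed region is $\succeq\hbar^{3/8}$. By Agmon's estimate, that set contributes $O(\hbar^\infty)$ to the expectation of any polynomially bounded function. Call a function \emph{flat} if it is $O(\max\{-q,0\}^M)$ for all $M$. Flat functions thus have expectation $O(\hbar^\infty)$.

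\emph{The homological equation.} We claim that every $f\in\cC$ can be written as
\begin{equation}\label{dec}
f=\cL p+c\,w'+\text{flat},\qquad p,c\in\cC,\quad\partial_zc=0,
\end{equation}
with $p$ vanishing near $z_1$. Since $\cL p/\sqrt q=(2\sqrt q\,p)'$, necessarily $c=I(f)$ when $\varsigma>0$.

We first remove the part near $z=0$. On $[0,z_0]$ we may use $y$ as a coordinate, and this does not change the class $\cC$. Fix $\eta>0$ with $4\eta\le y(z_0)$. Let $f_0$ be the product of $f$ with a cutoff equal to $1$ near $z=0$ and supported in $\{z\le z_0,\ y\le\eta\}$. Regard $G=f_0/y'$ as a function of $y$. Take a cutoff $\zeta$ equal to $1$ on $[0,2\eta]$ and supported in $[0,3\eta]$, and put
$$
p_0=\zeta(m)\zeta(y)\int_0^1G\big((1-t^2)m+t^2y\big)dt\quad(z\le z_0),\qquad p_0=0\quad(z\ge z_0).
$$
Then $p_0\in\cC$, because $(1-t^2)\tilde m$ and $t^2(y+\lambda^{-2})$ are both bounded by the argument of $G$ plus $\lambda^{-2}$. Since $\cL=y'\,(2(y-m)\partial_y+1)$, we have $\cL p_0=\zeta(m)f_0$ up to a term supported in $2\eta\le y\le3\eta$. Also $(1-\zeta(m))f_0$ is flat. So we may assume that $f$ vanishes in a fixed neighborhood of $0$ and, up to a flat term, near $z_1$.

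Now $f/w'$ is a uniformly smooth function $G_1(w)$. In the plane $(w,\varpi)$, solve
$$(\varpi\partial_w-w\partial_\varpi)\Psi=G_1-\bar G_1,$$
where $\bar G_1$ is the mean over circles and $\Psi$ has zero mean. Both $\bar G_1$ and $\Psi$ are weighted averages of rotations of $G_1$, so they are smooth. The first is radial and the second is odd in $\varpi$. We apply Whitney's theorem on even functions and a linear extension operator. They give smooth functions $c(\varsigma)$ and $p(w,\varsigma)$, depending linearly and continuously on $G_1$, such that
$$\bar G_1=c(w^2+\varpi^2),\qquad\Psi=2\varpi\,p(w,w^2+\varpi^2).$$
The equation becomes $2(\varsigma-w^2)\partial_wp-2wp=G_1-c$ for $\varsigma\ge w^2$. That is, $\cL p=f-cw'$ for $q\ge0$. The difference of the two sides is flat by Taylor's formula. Cutting off $p$ near $z_1$ proves \eqref{dec}.

\emph{Conclusion.} Iterating \eqref{dec} and \eqref{virial}, we get $\langle f\rangle=\tilde I(f)\langle w'\rangle+O(\lambda^{-M})$, where $\tilde I(f)\in c+\lambda^{-2l}\cC$ is independent of $z$. Divide by the same identity for $f=1$. This is possible for $\varsigma$ above a small negative constant, and by Agmon's estimate all the eigenvalues lie in this region. We obtain
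\begin{equation}\label{expect}
\langle f\rangle=c_f(s,e,m)+O(\lambda^{-M}),\qquad c_f\in\cC,\qquad c_f\in\frac{I(f)}{I(1)}+\lambda^{-2l}\cC\quad\text{for }\varsigma>0 .
\end{equation}
If $f$ depends only on $z$ and $f'\in\cC$, then also $\partial_mc_f\in\cC$. Only small $m$ needs checking. The correction is harmless, since $\partial_m\cC\subset\lambda^2\cC$. The term $I(f-f_0)$ is uniformly smooth by \eqref{I}. Finally $I(f_0)=\frac2\pi\int_0^\infty G(m+t^2)dt$, and $\partial_yG\in\cC$.

Take $f=v-z$, and cut off $c_f$ smoothly in $e$ and $\varsigma$ outside a neighborhood of the region containing the eigenvalues. Let $\Psi_0(e,m)$ be the flow of $e'=c_f(s,e,m)$ from $s=1$ to $s=0$. By \eqref{HF} and Gronwall's lemma,
$$2\hbar(N+d/2)=\Psi_0(E_a/\lambda^{2l},\hbar^2\mu^2)+O(\lambda^{-M}).$$
The variational equations give $\partial_e\Psi_0\asymp1$ and $\Psi_0,\partial_m\Psi_0\in\cC$. For $F(E,u)=\Psi_0(E/\lambda^{2l},\hbar^2u)/2\hbar-d/2$ these are the estimates \eqref{Fest}. As $M$ is arbitrary, the lemma follows.\qed

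\subsection{Proof of Lemma \ref{egorov}}

Use the variables $X=(x,\eta)$, $\eta=\lambda^{1-l}\xi$, so that $\nabla=\partial_X$. Then $s\mapsto P^{s\lambda^{1-l}}$ is the Heisenberg evolution, with Planck constant $\lambda^{1-l}$, of the Hamiltonian $h=|\eta|^2+\lambda^{2-2l}V(x)$. On the shell $h\asymp\lambda^2$, the derivatives of $h$ of order at least $2$ are bounded. We claim that on this shell the flow $\Phi^s$ of $h$ fulfills
\begin{equation}\label{flow}
|\nabla^k\Phi^s|\preceq\langle s\rangle^{C_k}\quad(k\ge1),\qquad\int_{s_0}^{s_0+1}\langle x(s)\rangle^{-1}ds\preceq\frac{\log\lambda}\lambda .
\end{equation}

By continuity it suffices to consider noncircular orbits, with nonzero angular momentum if $d\ge2$. The radial motion has period $T(X)=\frac\pi2I(1)\asymp1$, where $I$ is given by \eqref{I} for the potential $v$. There is $g(X)\in O(d)$ such that $\Phi^{jT(X)}(X)=g(X)^jX$ for all $j$. Both $T$ and $g$ are locally smooth. Differentiating gives $\nabla\Phi^{jT}(X)=O(j)$, with a constant which may depend on $X$.

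On the other hand $\nabla\Phi^{jT}(X)=g^jM^j$, where $M=g^{-1}\nabla\Phi^T(X)$ is uniformly bounded. So $M$ has spectral radius at most $1$. Its Schur triangular form then gives $\|M^j\|\preceq j^{2d-1}$, uniformly. With time reversal, this is the first estimate for $k=1$. The higher derivatives follow by induction from Duhamel's formula.

In a ball $|x|\le c\lambda$ one has $\frac{d^2}{ds^2}|x|^2\succeq\lambda^2$. So during each passage through the ball $|x(s)|\succeq\lambda|s-s_*|$, where $s_*$ is the time of closest approach. The speed is $O(\lambda)$, so a unit interval contains $O(1)$ passages reaching $|x|\le c\lambda/2$. This proves the second estimate.

We now use the usual construction in Egorov's theorem (see \cite{BR}). Put $p_{0,s}=p_\lambda\circ\Phi^s$ and
$$
p_{j,s}=\sum_{i=1}^j\int_0^s\{h,p_{j-i,s'}\}_{2i+1}\circ\Phi^{s-s'}ds' .
$$
Here $\{\cdot,\cdot\}_{r}$ is the term of the Moyal bracket with $r$ derivatives on each factor. By Duhamel's formula and \eqref{flow}, for $J$ large the quantization of $\sum_{j\le J}\lambda^{2j(1-l)}p_{j,s}$ differs from $P_\lambda^{s\lambda^{1-l}}$ by $O(\lambda^{-M}\langle s\rangle^{C_M})$. Induction gives $|p_{j,s}|\preceq\langle s\rangle^C\lambda^{m+}$ and
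$$|\nabla^kp_{j,s}|\preceq\langle s\rangle^{C}\lambda^{m+}\langle x(s)\rangle^{-1}\qquad(k\ge1).$$
If $P\in\cA^m$, the factor $\langle x(s)\rangle^{-1}$ is replaced by $\lambda^{-1}$, which gives the second assertion. The first follows by integrating in $s$ and using \eqref{flow}.\qed

\subsection{Proof of Lemma \ref{comm}}

We may assume $k\ge2$. Put $Q=\lambda^\sigma$ and drop the index $\lambda$. By \eqref{shiftL} and \eqref{shift}, a slow operator changes the label by $O(Q)$. So, at the price of a factor $Q^2$, it suffices to estimate the commutator on $\Ran\Pi_{a_0}$, for each $a_0$ with $\lambda_{a_0}\asymp\lambda$. Only labels with $|a-a_0|\preceq Q$ then occur, and we call them \emph{near}. Put
$$
R=\max\{\mu_0,\lambda^\rho\},\qquad Y_1=\lambda^{1-l}(H_0-E_{a_0}),\qquad Y_2=(\Lambda^2-\mu_0^2)/R .
$$
On near labels $|Y_1|+|Y_2|\preceq Q$.

\emph{Removing the full periods.} Let $|t|\preceq Q$. We claim that on near labels
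\begin{equation}\label{mod}
t(H_0-E_{a_0})\equiv s_1Y_1+s_2Y_2+G(Y_1,Y_2)+O(\lambda^{-M})\pmod{2\pi}.
\end{equation}
Here $|s_1|\preceq1$, $|s_2|\preceq Q$, and $G$ is a real polynomial. Its terms have degrees $j\ge2$ and coefficients $O(Q\lambda^{-\rho(j-1)})$.

Indeed, by Lemma \ref{BS} and Taylor's formula, $N-N_0$ is a polynomial $\sum c_{ij}Y_1^iY_2^j$ up to an arbitrarily high power of $1/\lambda$. Since $R\le\mu_0+\lambda^l\preceq\lambda^{l+1}$, the estimates \eqref{Fest} give
$$
c_{10}\asymp1,\qquad|c_{01}|\preceq R\lambda^{-l-1},\qquad|c_{ij}|\preceq\lambda^{-l-1-l(i+j-2)}\quad(i+j\ge2).
$$
The left side of \eqref{mod} is $t\lambda^{l-1}Y_1$. Subtract $2\pi\iota(N-N_0)$, where the integer $\iota=O(Q\lambda^{l-1})$ is chosen so that the coefficient of $Y_1$ becomes bounded. The terms of degree $j\ge2$ get coefficients $O(Q\lambda^{-2-l(j-2)})$, as required. The coefficient of $Y_2$ is $O(QR\lambda^{-2})$. If $R=\lambda^\rho$, this is $O(Q)$.

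If $R=\mu_0$, we also use the integer
$$L-L_0=\sqrt{\mu_0^2+\mu_0Y_2}-\mu_0=\tfrac12Y_2+\sum_{j\ge2}O(\mu_0^{1-j})Y_2^j .$$
Subtracting $2\pi\iota'(L-L_0)$, with an integer $|\iota'|\preceq Q\mu_0\lambda^{-2}$, makes the coefficient of $Y_2$ bounded. The new terms have coefficients $O(Q\lambda^{-2}\mu_0^{2-j})$, and $\mu_0\ge\lambda^\rho$. This proves \eqref{mod}.

On near labels $|G|\preceq Q^3\lambda^{-\rho}$. So, with negligible error, each $P_i^{t}$ can be replaced by a finite sum
\begin{equation}\label{replace}
\sum_{j\le J}\frac{(\im\ad_G)^j}{j!}\big(e^{\im s_2Y_2}Pe^{-\im s_2Y_2}\big),\qquad P=P_i^{s_1\lambda^{1-l}}.
\end{equation}
By Lemma \ref{egorov}, $P$ is a slow element of $\cA^0$.

\emph{The angular flow.} Let $(f_b)$ be a real orthonormal basis, for the Haar probability measure, of the polynomials of degree at most $CQ$ on $SO(d)$. It has $O(Q^{d^2})$ elements. The operators
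$$P_{(b)}=\int f_b(g)\pi(g)P\pi(g)^{-1}dg$$
are slow elements of $\cA^0$, uniformly in $b$. By locality, $P=\sum_bf_b(1)P_{(b)}$, and $\sum_bf_b(1)^2$ is the number of basis elements.

We have $[J_p,P_{(b)}]=\sum_cP_{(c)}(\varrho_p)_{cb}$, where $\varrho_p$ is the Hermitian matrix generating the corresponding left translations. Its norm is $O(Q)$. Put $\ell_p=J_p/R$. From $[J^2,P]=[J,[J,P]]+2[J,P]J$ we get
$$
[Y_2,P_{(b)}]=\sum_cP_{(c)}D_{cb},\qquad D=\sum_p\big(R^{-1}\varrho_p^2\otimes1+2\varrho_p\otimes\ell_p\big).
$$
The matrix of operators $D$ is selfadjoint, and its entries commute with all the $\Pi_a$. Therefore
\begin{equation}\label{ang}
e^{\im sY_2}P_{(b)}e^{-\im sY_2}=\sum_cP_{(c)}(e^{\im sD})_{cb}.
\end{equation}

\emph{Counting commutators.} Put $h=Q^2\lambda^{-\rho}$. We call \emph{letters} the slow elements $P$ of $\cA^0$, the $\ell_p$, the operators $y_i=hY_i$, and the entries of the matrices $e^{\im sD}$ with $|s|\preceq Q$. A \emph{word} is a product of a bounded number of letters. The \emph{mass} of a sum or integral of words is the total variation of its coefficients. A word has norm $\preceq\lambda^{0+}$ on $\Ran\Pi_{a_0}$, because only near labels occur. Below, the exponents $C$ depend only on $d$.

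The operators $\lambda^l[P,P']$ and $Q^{-1}[J_p,P]$ are letters, by Lemma \ref{calc}. So is $[Y_1,P]$: since $P$ is slow, it is an average as in Lemma \ref{egorov}. Moreover
$$[Y_2,P]=\sum_p\big(\ell_p[J_p,P]+[J_p,P]\ell_p\big),$$
and the $y_i$ commute with the letters of the other three kinds. So the commutator of $y_i$ with a letter has mass $O(Qh)$. As a polynomial in $y_1,y_2$, $G$ has coefficients $O(1/(Qh))$. Hence $\ad_G$ increases masses at most by a constant factor. By \eqref{ang}, the operator \eqref{replace} has mass $O(Q^C)$.

Next, the commutator of any two letters has mass $O(Q^C\lambda^{-\rho})$. For $[P,P']$, $[\ell_p,P]$ and $[y_i,\cdot]$ this follows from the above. Also $R[\ell_p,\ell_{p'}]$ is a bounded combination of the $\ell$'s. For the entries of the exponentials use
$$
[(e^{\im sD})_{ab},B]=2\im\sum_{c,c',p}(\varrho_p)_{cc'}\int_0^s(e^{\im(s-s')D})_{ac}\,[\ell_p,B]\,(e^{\im s'D})_{c'b}\,ds',
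$$
twice if $B$ is itself such an entry.

By the Leibniz rule, after the replacement \eqref{replace} the commutator in \eqref{multi} has mass $O(Q^{Ck}(Q^C\lambda^{-\rho})^{k-1})$. Since $k\le2(k-1)$, the lemma follows.\qed

\section{Proof of Theorem \ref{sharp}}

We construct, at a sequence of high energies, almost invariant line bundles over $\T^n$ which are topologically nontrivial. A reduction would give them nowhere vanishing sections.

\subsection{The perturbation}

Take a rapidly increasing sequence $\lambda_j$, $j\ge10$, with $\lambda_j^{2l}=E_{(N_j,0)}$. For fixed $j$ write
$$\lambda=\lambda_j,\qquad N=N_j,\qquad g=\lambda^{1/j},\qquad h=(\lambda g)^{-2},\qquad\hbar=\lambda^{-l-1}.$$
Fix a nonzero $f\ge0$ in $C_c^\infty(\frac14,\frac12)$, and a real $\chi_0\in C_c^\infty(\frac12,2)$ equal to $1$ near $1$. Given a quadratic form $w$ on $\R^d$, define the operator $[w]$ as follows. Start from the multiplication by $f(|x|/\lambda)w(x/|x|)$, and multiply its block $(a,b)$ by
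$$\chi_0(E_a/\lambda^{2l})\,\chi_0(E_b/\lambda^{2l})\,\chi\big((E_a-E_b)/c_0\lambda^{l-1}\big),$$
with $c_0$ small.

Since $V$ is a polynomial, $\lambda^{-2l}H_0$ is a standard semiclassical operator in the variables $(x/\lambda,\xi/\lambda^l)$, with Planck constant $\hbar$. We use the functional calculus, formula \eqref{filter}, and Egorov's theorem with polynomial bounds in time, which follow from the case $k=1$ of \eqref{flow}. They show that in these variables the symbol of $[w]$ is bounded in $C^\infty$ and supported in a fixed energy shell, up to $O(\lambda^{-\infty})$ in the Schwartz space.

Let
$$w_0=x_1^2+x_2^2+4\sum_{2<i<d}x_i^2,\qquad w_1=x_1^2-x_2^2,\qquad w_2=2x_1x_2 .$$
Let $\vartheta(\phi_1,\phi_2)$ be a smooth periodic function whose gradient is $(-1,0)$ at $(0,0)$ and $(1,0)$ at $(0,\pi)$, $(\pi,0)$, $(\pi,\pi)$. Put $\cR=e^{-\im g\vartheta J_{12}}$ and
$$
W=\sum_jW^{(j)},\qquad W^{(j)}=\frac{(-1)^{j+1}}{h}\,\cR\big(g^2[w_0]+g\sin\phi_1\,[w_1]+g\sin\phi_2\,[w_2]\big)\cR^{-1}.
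$$
A seminorm of $W^{(j)}$ in $\cS^\beta$ involving $r$ derivatives in $\phi$ is $O(\lambda^{2-\beta}g^{4+r})$. So $W\in\cS^\beta$ for every $\beta>2$. The $W^{(j)}$ act on disjoint ranges of energy.

\begin{lemma}\label{bundle}
If $\lambda_j$ is large enough, the following holds for all $\omega\in[1,2]^n$ and $1/j\le(-1)^j\epsilon\le j$. There are a smooth Hermitian $P(\phi)$ and a continuous projector $\tilde P(\phi)$ of rank one, both supported on the energies $E_a\le2\lambda^{2l}$, such that
$$\|P-\tilde P\|+\|[\cK,P]\|\le\lambda^{1-j},\qquad\|\partial_\phi P\|\le\lambda^3,$$
and the line bundle $\Ran\tilde P$ over $\T^n$ is nontrivial.
\end{lemma}

\begin{proof}
The constants may depend on $j$, and $o(1)$ refers to $\lambda\to\infty$. Let $\cZ$ be the sum of the spaces $\Ran\Pi_{(N,L)}$ with $L\le R:=\lambda^{5/2}$. We identify $\cZ$ with the space of the even spherical harmonics of degree at most $R$. Note that $\hbar R=o(1)$, $\hbar=o(h)$ and $hR\ge\lambda^{1/4}$.

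\emph{The operator $H_0$ on $\cZ$.} We use the notation of Sect.~\ref{sBS}. By \eqref{expect}, $c_{v-z}$ converges in $C^1$ to $I(v-z)/I(1)$, with $v=z^l$. The flow of this field conserves
$$\mathcal I=\sqrt m+\frac1\pi\int_{q>0}\sqrt q\,\frac{dz}z=\frac1{2\pi}\oint\sqrt q\,\frac{dz}z ,$$
where the contour surrounds $0$ and the allowed interval. At $s=0$ one has $\mathcal I=e/2$. Hence $\Psi_0/2\to\mathcal I|_{s=1}$ in $C^1$ near $(e,m)=(1,0)$. At that point $\partial_e\mathcal I>0$. The contour integral gives $\partial_m\mathcal I$ as a Hadamard finite part:
$$
\partial_m\mathcal I=-\frac1{2\pi}\,{\rm f.p.}\!\int_0^1\frac{z^{-3/2}dz}{\sqrt{1-z^l}}=-\frac{\Gamma(-\frac1{2l})\Gamma(\frac12)}{2\pi l\,\Gamma(\frac12-\frac1{2l})}>0 .
$$
So there is $c_1>0$ such that, uniformly for $L\le R+2$,
\begin{equation}\label{kin}
E_{(N,L)}=\lambda^{2l}-(c_1+o(1))\lambda^{-2}L(L+d-2).
\end{equation}

\emph{The operators $[w]$ on $\cZ$.} They change $L$ by $0$ or $\pm2$. By Lemma \ref{BS} and $\hbar R=o(1)$, on $\cZ$ they preserve $N$, and the cutoffs equal $1$ on the surviving blocks. So the block $(L,L')$ of $[w]$ is $c_{LL'}$ times that of the multiplication by $w$ on the sphere. Here $c_{LL'}=\int fu_Lu_{L'}\,dr$, and $u_L$ is the real radial eigenfunction, normalized in $L^2(dr)$, $r=|x|/\lambda$. By \eqref{expect}, $c_{LL}=c_{00}+O(\hbar^2\mu^2)$ and $c_{00}\to c_2>0$.

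The potentials minus the eigenvalues in the equations for $u_L$ and $u_{L+2}$ differ by $O(\hbar^2\mu)$ on $r\ge\frac14$. Integrating the Wronskian from infinity, the vectors $(u_L,\hbar u_L')$ and $(u_{L+2},\hbar u'_{L+2})$ have determinant $O(\hbar\mu)$ there. The interval $[\frac14,\frac12]$ lies inside the allowed region. On it the two fundamental matrices are bounded and differ by $O(\hbar\mu)$. The two vectors have length $\asymp1$, because $c_{LL}\asymp1$. So the lines spanned by $\sqrt fu_L$ and $\sqrt fu_{L+2}$ form an angle $O(\hbar\mu)$. Choosing the signs of the $u_L$ recursively, we get $c_{L,L+2}=c_{00}+O(\hbar^2\mu^2)$. Therefore, as quadratic forms on $\cZ$,
\begin{equation}\label{form}
\pm([w]-c_{00}w)\preceq\hbar^2\Lambda^2 .
\end{equation}

\emph{A two level system.} Write $\cR^{-1}\cK\cR=-\im\omega\cdot\partial_\phi+H(\phi)$. The compression of $H(\phi)$ to $\cZ$ is
$$H_\cZ=\lambda^{2l}-g^2A-g\,b(\phi)\cdot B,\qquad b=(\sin\phi_1,\ \sin\phi_2,\ \omega\cdot\partial_\phi\vartheta),$$
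where
$$A=g^{-2}(\lambda^{2l}-H_0)+|\epsilon|h^{-1}[w_0],\qquad B=\big(|\epsilon|h^{-1}[w_1],\ |\epsilon|h^{-1}[w_2],\ J_{12}\big).$$
By \eqref{kin} and \eqref{form}, as forms on $\cZ$,
$$\pm(A-A')\le o(1)(A'+1),\qquad A'=-c_1h\Delta_{S^{d-1}}+c_2|\epsilon|h^{-1}w_0 .$$
Also $\pm B_i\preceq A'+1$, since $|w_1|,|w_2|\le w_0$ and $|\langle\psi,J_{12}\psi\rangle|\le\|\sqrt{w_0}\,\psi\|\,\|\nabla_{S^{d-1}}\psi\|$.

On the projective space, $w_0$ has a single, nondegenerate, zero. By the harmonic approximation \cite{S}, the low eigenvalues and the rescaled eigenfunctions of $A'$ on even functions converge to those of $-c_1\Delta+c_2|\epsilon|w_0$ on $\R^{d-1}$. The truncation to $L\le R$ changes these eigenfunctions by $o(1)$ in the form norm, because $hR\to\infty$. So the same convergence holds for $A$.

The second level of the limit oscillator is spanned by $x_1\pm\im x_2$ times the ground state. The operator $A$ commutes with the group $O(2)$ acting on $(x_1,x_2)$. So $A$ has an exactly double eigenvalue, at distance $\succeq1$ from the rest of its spectrum. In a suitable basis of the eigenspace, the compression of $B$ converges to $(c\sigma_1,\pm c\sigma_2,\sigma_3)$. Here $c\ne0$ and the $\sigma_i$ are the Pauli matrices.

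The vector $b$ never vanishes. On the torus $(\phi_1,\phi_2)$, the map $b/|b|$ takes the value $(0,0,-1)$ only at $(0,0)$, which is a regular point. So its degree is $\pm1$. Apply analytic perturbation theory for forms \cite[Ch.~VII]{Ka} to $A+g^{-1}b\cdot B$. It shows that $H_\cZ$ has a simple eigenvalue whose projector $P_0$ and reduced resolvent $S$ fulfill
$$\partial_\phi^\alpha P_0=O(1),\qquad\partial_\phi^\alpha S=O(1/g).$$
The bundle $\Ran P_0$ is isomorphic to an eigenbundle of $cb_1\sigma_1\pm cb_2\sigma_2+b_3\sigma_3$. Its Chern number on the above torus is therefore $\pm1$.

\emph{The adiabatic expansion.} By \cite{N} there are Hermitian $P_k(\phi)$, $k\ge1$, such that
$$[H_\cZ,P_k]=\im\omega\cdot\partial_\phi P_{k-1},\qquad P_k=\sum_{i=0}^kP_iP_{k-i}.$$
Each $P_k$ is a finite sum of products of $P_0$, $S$ and their derivatives. Each product has degree $k$ in $S$ and positive degree in $P_0$. Put $P'=\sum_{k\le j^2}P_k$. Then $P'=P_0+O(1/g)$, and both $P'^2-P'$ and $[-\im\omega\cdot\partial_\phi+H_\cZ,P']$ are $O(g^{-j^2})=O(\lambda^{-j})$.

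It remains to remove the compression. The operator $hg^{-2}(\lambda^{2l}-H_\cZ)+1$ is the sum of two terms. The first is a function of $L$ comparable to $\langle hL\rangle^2$. The second changes $L$ by at most $2$, and it is $O(\langle hL\rangle)$ with all its derivatives in $\phi$. Bootstrap in the equations for $P_0$ and $S$ and in their derivatives. For every $r$, this shows that $\langle hL\rangle^r\partial_\phi^\alpha P_0$ and $\langle hL\rangle^r(\partial_\phi^\alpha S)\langle hL\rangle^{-r}$ are uniformly bounded. Hence so is $\langle hL\rangle^rP'$. Since $hR\ge\lambda^{1/4}$, $P'$ is $O(\lambda^{-\infty})$ on the modes $L\ge R-2$. These are the only modes of $\cZ$ on which $H$ and $H_\cZ$ differ.

Take $P=\cR P'\cR^{-1}$, and let $\tilde P$ be its spectral projector near $1$. We have $\|\partial_\phi P\|\preceq gR$, and for $\lambda_j$ large the stated bounds follow.
\end{proof}

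\subsection{The obstruction}

Fix $\epsilon\ne0$ and $\omega\in\Omega_\gamma$, and suppose that $U$ and $H_\infty$ exist. Take $j$ large with $(-1)^j\epsilon>0$. The constants below are independent of $j$.

Let $\psi$ be a unit vector in $\Ran\tilde P(0)$. By property 1, $\|H_\infty\psi\|\preceq\lambda^{2l}$. By property 1 and min-max, $H_\infty$ has polynomially many eigenvalues of size $O(\lambda^{2l})$. So it has a normalized eigenvector $e$ with $\|e\|_s\le C_s\lambda^s$ for $s\ge0$ and $|\langle e,\psi\rangle|^2\ge2\lambda^{-C}$.

Put $\Xi(\phi)=\langle U(\phi)e,P(\phi)U(\phi)e\rangle$. Since $Ue$ is an eigenfunction of $\cK$, Lemma \ref{bundle} and property 2 give, after increasing $C$,
$$\Xi(0)\ge\lambda^{-C},\qquad|\partial_\phi\Xi|\le\lambda^C,\qquad|\omega\cdot\partial_\phi\Xi|\le\lambda^{1-j}.$$
The Fej\'er mean of $\Xi$ of order $\lambda^{4C}$ approximates $\Xi$ within $\lambda^{-2C}$. For $k\ne0$ we have $|\hat\Xi(k)|\le\gamma^{-1}|k|^n\lambda^{1-j}$. So for large $j$ the oscillation of $\Xi$ is $O(\lambda^{-2C})$, and $\Xi\ge\lambda^{-C}/2$ everywhere. Thus $\tilde P(\phi)U(\phi)e$ is a continuous, nowhere vanishing section of $\Ran\tilde P$. This contradicts Lemma \ref{bundle}.\qed

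\appendix

\section{Proof of Lemma \ref{KAM}}

For matrices in the basis $(e_j)$ put
$$|R|_s=\sum_{i,j,k}|\hat R_{ij}(k)|\,{\rm w}^s,\qquad{\rm w}=|k|+\max\{i,j\}^{10}.$$
These norms are finite on $\cO^{-\infty}$, and $|\cdot|_0$ dominates the operator norm. The weight is subadditive in products. Hence $|\cdot|_0$ is an algebra norm and
$$|A_1\cdots A_r|_s\le r^s\sum_i|A_i|_s\prod_{i'\ne i}|A_{i'}|_0 .$$

\emph{One step.} Consider $\cK_*+R$, where $\cK_*=-\im\omega\cdot\partial_\phi+\diag(\cE_j)$ with real $\cE_j$, and $R$ is Hermitian. Let $K$ be large, and assume $|R|_0\le\eta:=K^{-2n-1}$. Let $R^\le$ be the part of $R$ with ${\rm w}\le K$. It only involves indices $i,j\le\bar\jmath:=K^{1/10}$. Call a triple $(i,j,k)$ with ${\rm w}\le K$ resonant if $|\cE_i-\cE_j+\omega\cdot k|\le\eta$, and let $Z$ be the resonant part of $R$.

Along a closed chain of at most $2\bar\jmath$ resonant triples, the sum $k$ of the Fourier indices fulfills $|k|\le2\bar\jmath K$ and $|\omega\cdot k|\le2\bar\jmath\eta$. So it vanishes, by the Diophantine condition. Using a spanning forest of the graph of the resonances, we find $k_i\in\Z^n$ such that $k=k_i-k_j$ for every resonant triple. Here $|k_i|\le\bar\jmath K$, and $k_i=0$ for $i>\bar\jmath$.

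Solve $\im[\cK_*,X]=R^\le-Z$ entry by entry, so that $|X|_s\le\eta^{-1}|R|_s$. Then $e^{\im X}(\cK_*+R)e^{-\im X}=\cK_*+Z+R'$, with
$$R'=R-R^\le+\int_0^1e^{\im tX}\,\im[X,R-(1-t)(R^\le-Z)]\,e^{-\im tX}dt .$$
Therefore $|R'|_0\le C\eta^{-1}|R|_0^2+K^{-s}|R|_s$ and $|R'|_s\le C_s|R|_s$.

Conjugation by $\diag(e^{\im k_i\cdot\phi})$ removes the dependence on $\phi$ from $\cK_*+Z$. A constant unitary matrix acting on the indices $i\le\bar\jmath$ then diagonalizes it. These two operations increase the weights at most by $3K^{1.1}$, and the $\ell^1$ norms at most by a factor $\bar\jmath$. So the new remainder fulfills
\begin{equation}\label{step}
|R_+|_0\le CK^{2n+2}|R|_0^2+K^{1-s}|R|_s,\qquad|R_+|_s\le C_sK^{0.1}(|R|_s+K^{1.1s}).
\end{equation}
The derivatives of order $r$ of the transformation have norm at most $C_rK^{1.1r}$.

\emph{Iteration.} Start from $R_0=\epsilon R$, and use $K=K_p$ at step $p$. By \eqref{step}, the bound
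$$|R_p|_s\le A_sK_p^{3s/4+1},\qquad A_s\ge1,$$
passes from $p$ to $p+1$ as soon as $K_p^{0.4}\ge2C_s$. So it holds for all $p$, with a suitable $A_s$, as long as the iteration is defined. With $\varepsilon_p=|R_p|_0$ we get
\begin{equation}\label{rec}
\varepsilon_{p+1}\le CK_p^{2n+2}\varepsilon_p^2+A_sK_p^{2-s/4}.
\end{equation}
Take $B=4n+5$ and $s=6B+12$. Choose $K_0$ large, and then $\epsilon_*$ so small that $A_s=1$ for this $s$ and $\varepsilon_0\le K_0^{-B}$. Then \eqref{rec} gives $\varepsilon_p\le K_p^{-B}$ for all $p$, and the iteration never stops.

Suppose now that $\varepsilon_p=O(K_p^{-B'})$ for some $B'\ge B$, and put $x_p=\varepsilon_pK_p^{B'+1/2}$. Using \eqref{rec} with $s$ large we get $x_{p+1}\le CK_p^{-1/4}x_p+C$, so $x_p$ is bounded. By induction, $\varepsilon_p=O(K_p^{-\infty})$.

Let $\cV_p$ be the product of the first $p$ transformations. Since they are unitary, the Leibniz rule gives
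$$\|\partial^\alpha_\phi\cV_p\|\le C_\alpha\Big(\sum_{i<p}K_i^{1.1}\Big)^{|\alpha|}\le C'_\alpha K_p^{|\alpha|}.$$
This concludes the proof.\qed

\end{document}
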